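# Trace reconstruction of random strings from exp((log log n)^{2+o(1)}) traces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix $q,q'\in[0,1)$. The *insertion-deletion channel* inserts $G_j$ uniform bits before the $j$th input bit, where the $G_j$ are independent and $\Pr[G_j=g]=(1-q')q'^{\,g}$. It then deletes each bit independently with probability $q$. The output is a *trace*. We ask how many independent traces are needed to recover an $n$-bit input.

### Previous results

**Random strings.** Following Peres and Zhai [PZ], Holden, Pemantle, Peres and Zhai [HPPZ] showed that $\exp(O(\log^{1/3}n))$ traces suffice. The best previous bound is Rubinstein's [R]:
$$\exp\big(O(\log^{1/5}n\,(\log\log n)^7)\big).$$
His algorithm takes time $n^{1+o(1)}$ for $q<1/2$ and polynomial time otherwise. Chase [C1] proved a lower bound of $\widetilde\Omega(\log^{5/2}n)$.

**Arbitrary strings.** The bound $\exp(O(n^{1/3}))$ of [DOS, NP] was improved to $\exp(\widetilde O(n^{1/5}))$ by Chase [C2] for deletions, and by Rubinstein [R] with insertions. In July 2026, Burudgunte, Valiant and Wang [BVW] proved that
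$$\exp\big((1-q)^{-7/3}(\log_2 n)^c\big)$$
traces suffice for the deletion channel, for a constant $c$ that their theorem leaves unspecified.

I also recall, but could not confirm, 2026 announcements by OpenAI of a worst-case upper bound $\exp((\log n)^{3+o(1)})$ and a lower bound $n^{\Omega(\log\log n)}$ for deletions. Theorem 2 below is stronger than the former and consistent with the latter. Neither is used.

### New results

**Theorem 1.** Fix $q,q'\in[0,1)$ and $\varepsilon>0$. For large $n$, a uniformly random $n$-bit string can be reconstructed with probability at least $1-1/n$ from
$$\exp\big((\log\log n)^{2+\varepsilon}\big)$$
traces, in time $n^{1+o(1)}$.

**Theorem 2.** Fix $q,q'\in[0,1)$ and $\varepsilon>0$. For large $n$, every $n$-bit string can be reconstructed with probability at least $1-2^{-n}$ from $\exp((\log n)^{2+\varepsilon})$ traces.

Theorem 1 improves the sample complexity in the main theorem of [R], and also its running time when $q\ge1/2$. It rests on a new worst-case estimate. As Theorem 2 shows, this estimate replaces the exponent $c$ of [BVW] by $2+o(1)$ and allows insertions.

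Unlike [BVW], we treat only fixed channel parameters. Theorem 2 makes no claim about running time. In Theorem 1, arithmetic with the known parameters and sampling one channel operation take unit time.

### Conventions and the local theorem

Bits are $\pm1$. Constants $c,C>0$ may depend on $q,q',\varepsilon$. Neither constants nor the meaning of "large" depend on the strings.

We describe the channel by a pointer $j$ and independent operations:

- with probability $\iota=q'(1-q)/(1-qq')$, output a uniform bit;
- with probability $\kappa=(1-q')(1-q)/(1-qq')>0$, output $x_j$ and advance the pointer;
- with probability $\delta=1-\iota-\kappa$, advance the pointer without output.

The trace is *started at $S$* if the pointer is initially $S$. Both theorems follow from the next one.

**Theorem 3.** Fix $\varepsilon>0$ and let $N$ be a large integer. Let $x,y\in\{\pm1\}^{\mathbb Z}$ agree at all negative positions and differ at $0$. Let $S$ be a random integer, independent of the channel, with $|S+N|\le N^{0.9}$. Then the laws of the first $\lceil N^{1.1}\rceil$ bits of the traces of $x$ and $y$ started at $S$ have total variation distance at least $\exp(-(\log N)^{2+\varepsilon})$.

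### Method and credit

From [BVW] we take the overall strategy: repeatedly square the scale around the first discrepancy, multiply statistics together, use one-sidedness to bound Fourier transforms from below, and study the ratio of the two transforms.

The main new ingredient is a four-point inequality (Lemma 6), used in place of their linearity test. It needs only one good pair of frequencies for each frequency difference, and it draws on several earlier scales at once. Nearly squaring the scale then raises the signal only to the power $4+o(1)$. This gives the exponent $\log_24=2$. We also invert the channel only once, at the end, so no further factor is lost at each scale.

The generating functions in Section 5 extend those of [DOS, NP, C2, R]. The block-majority test and two-stage alignment in Section 6 follow ideas of [HPPZ]. The proofs use only textbook complex analysis and probability.

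## 2. Words

Fix $x,y$ as in Theorem 3 until that theorem is proved.

A *word* of length $k\ge1$ is a sequence $W=((e_1,z_1),\dots,(e_k,z_k))$ with $e_l\in\{0,1\}$ and $z_l\in\mathbb C$, $|z_l|<1$. We call the $z_l$ its *ratios*. With $t_{k+1}=t$ and $0^0=1$, put
$$f_W^x(t)=\sum_{t_1<\dots<t_k<t}\ \prod_{l=1}^k x_{t_l}^{e_l}\,(1-|z_l|)\,z_l^{\,t_{l+1}-t_l-1}.\tag{1}$$
The absolute values of the terms sum to $1$, so $|f_W^x|\le1$. The difference $h_W=f_W^x-f_W^y$ vanishes for $t\le0$. For $\operatorname{Re}s>0$ define
$$H_W(s)=\sum_{t\ge1}h_W(t)e^{-st},\qquad\text{so that}\qquad |H_W(s)|\le 2/\operatorname{Re}s .$$

Conjugating the ratios conjugates $f_W^x$. If $W*z$ denotes $W$ with $(0,z)$ appended, then
$$\sum_{u\ge1}z^uf_W^x(t-u)=\frac{z}{1-|z|}\,f^x_{W*z}(t).\tag{2}$$

The next lemma is the usual quasi-shuffle expansion of iterated sums.

**Lemma 4.** Let $W_1,\dots,W_p$, with $p\le4$, have total length at most $K$. Then $\prod_jf_{W_j}^x(t)$ is a sum of at most $16^K$ terms $a_Vf_V^x(t)$, where $|a_V|\le1$ and neither $a_V$ nor $V$ depends on $x$ or $t$. Each $V$ has length at most $K$, and each of its ratios is a product of one to four ratios of the $W_j$.

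*Proof.* Expand the product, and let $u_1<\dots<u_m$ be the distinct summation indices, with $u_{m+1}=t$. Group the terms according to which factors use each $u_r$. There are at most $16^K$ such patterns.

Fix a pattern. Each factor that has used an index $\le u_r$ has a current ratio, namely the ratio attached to its last such index. Let $v_r$ be the product of these current ratios. Every integer strictly between $u_r$ and $u_{r+1}$ contributes a factor $v_r$.

The position $u_r$ contributes a power of $x_{u_r}$, whose exponent we reduce modulo $2$, and a constant. This constant is a product of some current ratios and of one factor $1-|z|$ for each ratio $z$ attached to $u_r$. There is at least one such $z$, and $|v_r|\le|z|$. So the constant has modulus at most $1-|v_r|$, as required. ∎

## 3. Two analytic lemmas

**Lemma 5 (pairs of frequencies).** Let $\Phi$ be holomorphic near the half-plane $\operatorname{Re}s\ge0$, with $|\Phi|\le1$ on it. Suppose $|\Phi(a+i\theta_0)|\ge e^{-A}$, where $a>0$ and $A\ge2$. Then for every real $\omega$ with $|\omega|\le a/A$ there is $\theta$ with $|\theta-\theta_0|\le aA$ and
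$$|\Phi(i\theta)\,\Phi(i\theta+i\omega)|\ge e^{-2A-8}.$$

*Proof.* Let $u(\theta)=-\log|\Phi(i\theta)|\ge0$ and $P(\theta)=a/(\pi(a^2+(\theta-\theta_0)^2))$. The Poisson inequality for bounded holomorphic functions gives $\int uP\le A$. Since $|(\log P)'|\le1/a$, we also have
$$\int u(\theta+\omega)P(\theta)\,d\theta\le e^{1/A}A\le A+2.$$
The interval $|\theta-\theta_0|\le aA$ has $P$-mass at least $1-1/A$. So at some point of it,
$$u(\theta)+u(\theta+\omega)\le\frac{2A+2}{1-1/A}\le2A+8.\qquad∎$$

**Lemma 6 (four-point inequality).** Let $M,L\ge1$ be integers, $0<\beta\le1$, and $0<\Theta_0\le\dots\le\Theta_M\le2\pi$. For $0\le m\le M$, let $F_m,G_m:\mathbb R\to\mathbb C$ have modulus at most $1$, and put $D_m=(F_m-G_m)/2$. Assume:

(a) $|D_0(\theta)|\ge\beta$ for some $|\theta|\le\Theta_0$;

(b) for $1\le m\le M$ and every $|\omega|\le\Theta_{m-1}$, there are $\theta,\theta+\omega\in[-\Theta_m,\Theta_m]$ with $|D_m(\theta)D_m(\theta+\omega)|\ge\beta$.

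A *sample* is a triple $(\theta,F_m(\theta),G_m(\theta))$ or $(-\theta,\overline{F_m(\theta)},\overline{G_m(\theta)})$ with $|\theta|\le\Theta_M$. Then there are two, three or four samples $(\theta_j,a_j,b_j)$, not necessarily distinct, such that
$$\Big|\sum_j\theta_j\Big|\le\frac1L,\qquad \Big|\prod_ja_j-\prod_jb_j\Big|\ge\frac{\beta^{2+1/M}}{10^5L}.$$

*Proof.* Put $\nu=\beta^{1/M}/(10^5L)$. Suppose that every such difference of products, with $|\sum\theta_j|\le1/L$, is smaller than $\nu\beta^2$.

Let $E_m=\{\theta:|\theta|\le\Theta_m,\ |D_m(\theta)|\ge\beta\}$. Both frequencies in (b) lie in $E_m$, and all the $E_m$ are nonempty. On $E_m$ we have $\max(|F_m|,|G_m|)\ge\beta$. Pairing a sample with its conjugate gives $\big||F_m|^2-|G_m|^2\big|\le\nu\beta^2$. Hence $r_m=F_m/G_m$ is defined on $E_m$, and $1/2\le|r_m|\le2$.

Put $\gamma_m=|r_m-1|=2|D_m|/|G_m|$ and $\Gamma_m=\sup_{E_m}\gamma_m$. On $E_m$,
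$$\beta\le\gamma_m\le3,\qquad 1/|G_m|\le\gamma_m/|D_m|.\tag{3}$$

Fix $m\ge1$ and write $\Gamma=\Gamma_m$. For each $|\omega|\le\Theta_{m-1}$ choose $\theta$ as in (b), and set
$$\rho(\omega)=r_m(\theta+\omega)\overline{r_m(\theta)}.$$
This quotient comes from two samples of total frequency $\omega$. It has modulus at least $1/4$. By (3), its denominator $G_m(\theta+\omega)\overline{G_m(\theta)}$ has modulus at least $\beta/\Gamma^2$.

Our supposition for two and for four samples now gives
$$|\rho(0)-1|\le\nu\Gamma^2,\qquad |\rho(\omega)\overline{\rho(\omega')}-1|\le\nu\Gamma^4\quad\text{if }|\omega-\omega'|\le1/L.$$
Apply the second inequality to $(\omega,\omega')$ and to $(\omega',\omega')$, and subtract. This gives $|\rho(\omega)-\rho(\omega')|\le8\nu\Gamma^4\le216\nu\Gamma$. Walking from $0$ to $\omega$ in at most $7L$ steps, we obtain
$$|\rho(\omega)-1|\le1515\,L\nu\Gamma\qquad(|\omega|\le\Theta_{m-1}).$$

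Now take $\omega\in E_{m-1}$, and write $\gamma=\gamma_{m-1}(\omega)$. Our supposition for three samples, together with (3), gives
$$|r_{m-1}(\omega)\overline{\rho(\omega)}-1|\le\nu\beta^2\cdot\frac\gamma\beta\cdot\frac{\Gamma^2}\beta\le\frac\gamma2 .$$
Therefore $\gamma\le\gamma/2+2|\rho(\omega)-1|$, so $\gamma\le6060L\nu\Gamma$.

We have shown that $\Gamma_{m-1}\le\beta^{1/M}\Gamma_m/10$. Iterating yields $\beta\le\Gamma_0\le3\beta/10^M$, a contradiction. ∎

## 4. Changing the scale

Call $W$ an **$(L,A)$-witness** if
$$|H_W(1/L+i\xi)|\ge e^{-A}\quad\text{for some real }\xi\text{ with }|\xi|\le A^2/L.$$
This property persists when $A$ increases.

### 4.1 From products to words

Let $A,L$ be integers, with $A$ larger than an absolute constant and $A^5\le L\le e^A$. Put $r=100A$ and $\ell=\lfloor L/r\rfloor$.

Let $w$ be the convolution of the uniform distribution on $\{1,\dots,2L\}$ with $r$ copies of the uniform distribution on $\{0,\dots,\ell-1\}$. It is supported in $[1,3L]$, is at most $1/(2L)$ everywhere, and equals $1/(2L)$ on $[L,2L]$. Writing $\nabla g(t)=g(t)-g(t-1)$, we have
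$$\|\nabla^jw\|_1\le(2/\ell)^j\qquad(0\le j\le r).\tag{4}$$

Define
$$U^x_{W,\theta}(t)=\sum_uw(t-u)f_W^x(u)e^{-i\theta u},\qquad F_W(\theta)=U^x_{W,\theta}(2L),\qquad G_W(\theta)=U^y_{W,\theta}(2L).$$
These have modulus at most $1$. Conjugating $F_W(\theta)$ and $G_W(\theta)$ amounts to conjugating the ratios and negating $\theta$. Also $(F_W(\theta)-G_W(\theta))/2=\Phi_W(i\theta)$, where
$$\Phi_W(s)=\tfrac12\sum_{t\ge1}w(2L-t)h_W(t)e^{-st}.$$
The function $\Phi_W$ is entire, and $|\Phi_W|\le1$ on $\operatorname{Re}s\ge0$.

**Lemma 7.** Let $W_1,\dots,W_p$, with $p\le4$, each have length at most $k$. Suppose that $|\sum\theta_j|\le1/L$ and
$$\eta:=\Big|\prod_jF_{W_j}(\theta_j)-\prod_jG_{W_j}(\theta_j)\Big|\ge e^{-20A}.$$
Then there are a word $V$ of length at most $4k+4$ and $|\xi|\le A^2/L$ with
$$|H_V(1/L+i\xi)|\ge\eta\,L^{-5}\,16^{-4k-4}.$$
Each ratio of $V$ is a product of one to four numbers. Each of these is a ratio of some $W_j$, or is $e^{-1/L+i\theta}$ with $|\theta|\le\max_j|\theta_j|+A^2/L$.

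*Proof.* Put $X=A^2/(2L)$. Since $\ell\ge L/(200A)$ and $A$ is large,
$$|1-e^{-s}|\ge X/2\ge8e/\ell\qquad\text{if }|\operatorname{Re}s|\le1/L,\ X\le|\operatorname{Im}s|\le\pi.\tag{5}$$

*Finding a low frequency.* Let $\Delta(t)=\prod_jU^x_{W_j,\theta_j}(t)-\prod_jU^y_{W_j,\theta_j}(t)$. It vanishes for $t\le0$, and $|\Delta(2L)|=\eta$. Put $Q(s)=\sum_t\Delta(t)e^{-st}$. Fourier inversion gives a point $s$ with
$$\operatorname{Re}s=1/L,\qquad|\operatorname{Im}s|\le\pi,\qquad|Q(s)|\ge\eta/e^2.$$

By (4) and the discrete Leibniz rule, $\|\nabla^r\Delta\|_\infty\le2(8/\ell)^r$. Hence $|1-e^{-s}|^r|Q(s)|\le2L(8/\ell)^r$. If $|\operatorname{Im}s|\ge X$, then (5) gives $|Q(s)|\le2Le^{-r}<\eta/e^2$. So $|\operatorname{Im}s|<X$. Put $s'=s+i\sum\theta_j$, and note that $|\operatorname{Im}s'|\le A^2/L$.

*Expanding the window.* Let $\hat w(\xi)=\sum_uw(u)e^{(1/L-i\xi)u}$, so that $|\hat w|\le e^3$. Since $\nabla^rw$ is supported in $[1,4L]$, (4) and (5) give $|\hat w(\xi)|\le e^{4-r}$ for $X\le|\xi|\le\pi$. By Fourier inversion and (2),
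$$e^{i\theta t}U^x_{W,\theta}(t)=\frac1{2\pi}\int_{-\pi}^{\pi}\hat w(\xi)\,\frac{z}{1-|z|}\,f^x_{W*z}(t)\,d\xi,\qquad z=e^{-1/L+i(\theta+\xi)} .$$
Here $|z|/(1-|z|)\le L$.

Substitute this for every factor in $Q(s)$. We get an integral, over $\xi_1,\dots,\xi_p$ and against a complex measure of total variation at most $(e^3L)^4$, of
$$\sum_{t\ge1}e^{-s't}\Big(\prod_jf^x_{W_j*z_j}(t)-\prod_jf^y_{W_j*z_j}(t)\Big).\tag{6}$$
The modulus of (6) is at most $2L$. So the region where some $|\xi_j|\ge X$ contributes at most $8e^{13}L^5e^{-r}\le e^{-90A}$. Consequently, for some choice with all $|\xi_j|<X$, the modulus of (6) is at least $\eta/(2e^{14}L^4)\ge\eta L^{-5}$. Now apply Lemma 4 and take the largest term. ∎

### 4.2 Base case and inductive step

**Lemma 8.** There is an absolute constant $L_*$ such that every integer $L\ge L_*$ has an $(L,14\log L)$-witness of length at most $8$. Its ratios are products of one to four numbers, each equal to $0$ or to $e^{-1/L+i\theta}$ with $|\theta|\le7$.

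*Proof.* Take $A=\lceil\log L\rceil$ and $W=((1,0))$, so that $f_W^x(t)=x_{t-1}$. Then $\Phi_W(i\theta)$ is a polynomial in $e^{-i\theta}$ whose lowest coefficient is $\pm1/(2L)$. By Jensen's formula, the mean of $\log|\Phi_W(i\theta)|$ over a period is at least $-\log(2L)$. So for every $\omega$, some $|\theta|\le\pi$ satisfies
$$|\Phi_W(i\theta)\Phi_W(i\theta+i\omega)|\ge\beta:=(2L)^{-2}.$$

Apply Lemma 6 with $M=1$, $\Theta_0=\pi$, $\Theta_1=2\pi$, and $(F_m,G_m)=(F_W,G_W)$ for both $m$. It gives a difference of products $\eta\ge L^{-8}$. Lemma 7 finishes the proof. ∎

**Lemma 9.** Let $M\ge1$, $A$ and $R\ge A^3$ be integers, with $A$ large. For $0\le m\le M$ put $L_m=RA^{5(M-m)}$, and let $W_m$ be an $(L_m,A)$-witness of length at most $k$. Then every integer $L$ with $RA^{5M+5}\le L\le e^A$ has an $(L,A')$-witness of length at most $4k+4$, where
$$A'=(4+2/M)A+C_0(k+\log L)$$
and $C_0$ is absolute. Its ratios are products of one to four numbers. Each of these is a ratio of some $W_m$, the conjugate of one, or $e^{-1/L+i\theta}$ with $|\theta|\le2A^3/R$.

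*Proof.* Use the window with parameters $A,L$. We have $2Lw(2L-t)=1$ for $1\le t\le L$, and $0\le2Lw\le1$ everywhere. Hence, on the line $\operatorname{Re}s=1/L_m$,
$$|4L\Phi_{W_m}(s)-H_{W_m}(s)|\le2L_me^{-L/L_m}\le e^{-A}/2.$$
So at the witnessing point, $|\Phi_{W_m}|\ge e^{-\hat A}$, where $\hat A=A+\log(8L)\le3A$.

Put $\beta=e^{-2\hat A-8}$ and $\Theta_m=A^3/L_m\le1$. For $m\ge1$,
$$\Theta_{m-1}=\frac1{A^2L_m}\le\frac1{\hat AL_m}.$$
Lemma 5 therefore gives hypothesis (b) of Lemma 6 for $(F_{W_m},G_{W_m})$, because both frequencies it provides have modulus at most $(A^2+3A+1)/L_m\le\Theta_m$. With $m=0$ and $\omega=0$, it gives hypothesis (a).

Lemma 6 now provides a difference of products $\eta$ with
$$\log(1/\eta)\le(2+1/M)(2\hat A+8)+\log(10^5L).$$
The right side is at most $20A$, and it equals $(4+2/M)A+O(\log L)$. Apply Lemma 7. ∎

### 4.3 Iteration

**Proposition 10.** Fix $\varepsilon>0$. Every large integer $L$ has an $(L,(\log L)^{2+\varepsilon})$-witness of length at most $(\log L)^{2+\varepsilon}$, all of whose ratios satisfy
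$$|z|\le e^{-1/L},\qquad|1-z|^2\le(\log L)^\varepsilon(1-|z|).$$

*Proof.* Fix $\alpha\in(0,1/100)$, small in terms of $\varepsilon$. Put $\Lambda=\log L$, $B=\lceil\Lambda^\alpha\rceil$ and $M=\lceil4/\alpha\rceil$. Define
$$R_0=B,\qquad R_{j+1}=\begin{cases}BR_j&\text{if }R_j<\Lambda^{1/\alpha}\quad\text{(an early step)},\\ R_j^{\,2-5\alpha}&\text{otherwise}\quad\text{(a late step)}.\end{cases}$$
There are at most $\alpha^{-2}$ early steps. Hence
$$c(2-5\alpha)^j\log B\le\log R_j\le2^j\log B.$$
The least $J$ with $R_J\ge L$ therefore satisfies $J\le\log\Lambda/\log(2-5\alpha)+O(1)$.

For a large constant $C_1=C_1(\alpha)$, set
$$k_j=12\cdot4^j-4,\qquad A_j=\lceil C_1(4+\alpha)^j\log B\rceil,\qquad P_j=4A_j^{5M+8}.$$
For large $L$ we have $A_j\le(\log R_j)^3$ for all $j$. It follows that $P_j\le R_j^{\alpha/2}$ for all $j$, and that $P_j\le B$ at early steps.

An *atom* is either $0$ or a number $e^{-b+i\theta}$ with $b\ge1/L$ that satisfies one of
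$$\text{(I)}\quad|\theta|\le B^2b,\qquad\qquad\text{(II)}\quad\theta^2\le b/\Lambda^4 .$$
The conjugate of an atom is an atom.

*Claim.* Every integer $L'\in[L_*,\min(R_j,L)]$ has an $(L',A_j)$-witness of length at most $k_j$ whose ratios are products of between $1$ and $4^{j+1}$ atoms.

For $j=0$ this is Lemma 8, since $7\le B^2/L'$.

For the step from $j$ to $j+1$, we need only consider $R_j<L'\le\min(R_{j+1},L)$. Apply Lemma 9 with $A=A_j$, $R=\lfloor R_j/A_j^{5M+5}\rfloor$, and $L'$ in place of $L$. Its hypotheses hold because $R\ge\max(A_j^3,L_*)$ and $\log R_{j+1}\le A_j$. The new length is at most $4k_j+4\le k_{j+1}$. By the choice of $C_1$,
$$A'\le(4+\alpha/2)A_j+C_0(12\cdot4^j+2^{j+1}\log B)\le A_{j+1}.$$
The new factors $e^{-1/L'+i\theta}$ have $|\theta|\le P_j/R_j$. At an early step, $|\theta|L'\le P_jB\le B^2$. At a late step, $\theta^2L'\le P_j^2R_j^{-5\alpha}\le\Lambda^{-4}$. So they are atoms, and the claim follows.

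Take $j=J$ and $L'=L$. For small $\alpha$ we have $k_J,A_J\le\Lambda^{2+\varepsilon}$ and $4^{J+1}\le\Lambda^4$. Every ratio has $|z|\le e^{-1/L}$.

If $|z|\le1/e$, then $|1-z|^2\le8(1-|z|)$. Otherwise write $z=e^{-b+i(\theta_1+\theta_2)}$ with $b\le1$, where $\theta_1$ and $\theta_2$ collect the atoms of types (I) and (II). Then $|\theta_1|\le B^2b$, and Cauchy–Schwarz gives $\theta_2^2\le b$. Since $b\le2(1-|z|)$,
$$\begin{aligned}|1-z|^2&\le(1-|z|)+\min\{(\theta_1+\theta_2)^2,4\}\\&\le(1-|z|)+3|\theta_1|+2b\ \le\ 11B^2(1-|z|).\end{aligned}$$
Finally, $11B^2\le\Lambda^\varepsilon$ for small $\alpha$ and large $L$. ∎

## 5. From words to traces

We first move the ratios into a region where the channel can be inverted stably.

**Lemma 11.** Fix $\varepsilon,c_0>0$. For large $N$ there are a word $W$ of length at most $(\log N)^{2+\varepsilon}$ and a point $s=1/N+i\theta$ with $|\theta|\le N^{-0.94}$ such that
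$$|H_W(s)|\ge\exp(-(\log N)^{2+\varepsilon}).$$
All ratios of $W$ satisfy $1-|z|\ge N^{-0.96}$ and $|1-z|^2\le c_0(1-|z|)$.

*Proof.* Put $L=\lceil N^{0.95}\rceil$, $A=(\log N)^{2+\varepsilon/3}$ and $B=(\log N)^{\varepsilon/3}$. Take the word $V$ given by Proposition 10 with parameter $\varepsilon/3$. Let $z_1,\dots,z_k$ be its ratios, so $k\le A$.

Apply Lemma 5 to $H_V(\,\cdot+1/N)/(2N)$ with $\omega=0$. It gives $s=1/N+i\theta$ with $|\theta|\le N^{-0.94}$ and $|H_V(s)|\ge e^{-A-4}$.

Let $\lambda_l=(1+z_l)/(1-z_l)$. Then $\operatorname{Re}\lambda_l=(1-|z_l|^2)/|1-z_l|^2\ge1/B$. For $\operatorname{Re}\zeta\ge-1/(2B)$, let $V(\zeta)$ be $V$ with its ratios replaced by
$$z_l(\zeta)=\frac{\lambda_l+\zeta-1}{\lambda_l+\zeta+1}.$$
Thus $V(0)=V$, and
$$1-|z_l(\zeta)|^2=\frac{4\operatorname{Re}(\lambda_l+\zeta)}{|\lambda_l+\zeta+1|^2}.$$
We have $\operatorname{Re}(\lambda_l+\zeta)\ge\frac12\operatorname{Re}\lambda_l$ and $|\lambda_l+\zeta+1|\le2|\lambda_l+1||\zeta+2|$. Hence
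$$1-|z_l(\zeta)|\ge\frac{1-|z_l|}{16|\zeta+2|^2}.\tag{7}$$

Consider
$$\Psi(\zeta)=e^{\zeta^2}H_{V(\zeta)}(s)\prod_{l=1}^k\frac{1-|z_l|}{16(\zeta+2)^2(1-|z_l(\zeta)|)}.$$
It is holomorphic, because the factors $1-|z_l(\zeta)|$ cancel those in (1). By (7),
$$|\Psi(\zeta)|\le|e^{\zeta^2}|\,|H_{V(\zeta)}(s)|\le2N|e^{\zeta^2}|.\tag{8}$$
Also $|\Psi(0)|\ge64^{-k}e^{-A-4}$.

Apply the three-lines theorem on the strip $-1/(2B)\le\operatorname{Re}\zeta\le2/c_0$. At $\zeta=0$ the right edge has weight $1/(1+4B/c_0)$, and on the left edge $|\Psi|\le6N$. So some $\zeta$ on the right edge has $|\Psi(\zeta)|\ge e^{-CBA}$, where $C$ depends on $c_0$. By (8), this point satisfies
$$|H_{V(\zeta)}(s)|\ge e^{-C'BA},\qquad|\zeta|^2\le C'BA.$$

Take $W=V(\zeta)$. Then (7) gives $1-|z_l(\zeta)|\ge N^{-0.96}$. The inequality $\operatorname{Re}(\lambda_l+\zeta)\ge2/c_0$ gives $|1-z_l(\zeta)|^2\le c_0(1-|z_l(\zeta)|)$. ∎

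Let $K(g,T)$ be the probability that the $T$th output bit is a copy of the $g$th input bit. Let $Y_1,Y_2,\dots$ be the trace of $x$ started at a fixed $S$. Inserted bits are independent with mean zero, and the channel restarts after each copy. Therefore, for $T_1,\dots,T_p\ge1$,
$$\mathbb E\prod_{a=1}^pY_{T_1+\dots+T_a}=\sum_{g_1,\dots,g_p\ge1}\ \prod_{a=1}^pK(g_a,T_a)\,x_{S-1+g_1+\dots+g_a}.\tag{9}$$

**Lemma 12.** There are $c_1,c,C>0$, depending only on the channel, with the following property. Suppose that $v_1,\dots,v_m$, with $m\ge1$, satisfy $1-|v_l|\ge1/(2N)$ and $|1-v_l|^2\le c_1(1-|v_l|)$. Then there is a sequence $\psi(T)$, $T\ge1$, such that for $|\zeta|<1$,
$$\sum_{g,T}K(g,T)\psi(T)\zeta^g=\prod_{l=1}^m\frac{\zeta}{1-v_l\zeta},\qquad\sum_T|\psi(T)|\Big(1+\frac cN\Big)^T\le\prod_{l=1}^m\frac C{1-|v_l|}.$$

*Proof.* Each output consists of a run of deletions followed by an insertion or a copy. Hence
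$$\sum_gK(g,T)\zeta^g=\frac{\kappa\zeta}{1-\delta\zeta}\,\chi(\zeta)^{T-1},\qquad\chi(\zeta)=\frac{\iota+\kappa\zeta}{1-\delta\zeta}.$$
Put $\varphi(v)=(v-\delta)/(\kappa+\iota v)$, and define $\psi$ by
$$\sum_{T\ge1}\psi(T)X^{T-1}=\frac{\kappa+\iota\delta}{\kappa}\,(X-\iota)^{m-1}\prod_{l=1}^m\frac1{(\kappa+\iota v_l)(1-\varphi(v_l)X)}.$$

We have $\varphi(1)=1$ and $\varphi'(1)>0$. Near $v=1$,
$$|\varphi(v)|^2=1-2\varphi'(1)\operatorname{Re}(1-v)+O(|1-v|^2).$$
The hypothesis implies $|1-v_l|\le c_1$. So for small $c_1$ we have $1-|\varphi(v_l)|\ge c'(1-|v_l|)$ and $|\kappa+\iota v_l|\ge\kappa/2$. Expanding the geometric series gives the norm bound, with $c=c'/4$.

For the identity, substitute $X=\chi(\zeta)$, which has modulus at most $1$, and use
$$\chi-\iota=\frac{(\kappa+\iota\delta)\zeta}{1-\delta\zeta},\qquad(\kappa+\iota v)(1-\varphi(v)\chi)=\frac{(\kappa+\iota\delta)(1-v\zeta)}{1-\delta\zeta}.\qquad∎$$

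### Proof of Theorem 3

Take $W=((e_l,z_l))_{l\le k}$ and $s$ from Lemma 11, with $c_0=c_1/4$. Put $u=e^{-s}$, $v_0=u$, and $v_l=uz_l$ for $l\ge1$. For large $N$ we have $|1-u|^2\le c_0(1-|u|)$. Since $|1-uz|^2\le2|1-u|^2+2|1-z|^2$, all the $v_l$ satisfy the hypotheses of Lemma 12.

First fix $S$. Let $f^{x,S}_W$ be the sum (1) restricted to $t_1\ge S$. In terms of the gaps $g_0=t_1-S+1$ and $g_l=t_{l+1}-t_l$,
$$\sum_tu^{t-S+1}f_W^{x,S}(t)=u^{k+1}\prod_{l=1}^k(1-|z_l|)\sum_{g_0,\dots,g_k\ge1}\ \prod_{l=0}^kv_l^{g_l-1}\prod_{l=1}^kx^{e_l}_{S-1+g_0+\dots+g_{l-1}}.\tag{10}$$

Let $l_1<\dots<l_p$ be the indices with $e_l=1$. There is at least one, since $H_W\ne0$. Put $l_0=0$, and let block $a$ consist of the gaps $g_l$ with $l_{a-1}\le l<l_a$. The total weight of the choices in block $a$ with sum $g$ is the coefficient of $\zeta^g$ in the product of $\zeta/(1-v_l\zeta)$ over that block.

Let $\psi_a$ be the sequence from Lemma 12 for block $a$, and define
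$$Z=u^{k+1}\prod_{l=1}^k(1-|z_l|)\prod_{l=l_p}^k\frac1{1-v_l}\sum_{T_1,\dots,T_p\ge1}\ \prod_{a=1}^p\psi_a(T_a)\,Y_{T_1+\dots+T_a}.$$
This function of the trace does not involve $S$. By (9), its expectation is (10), and likewise for $y$.

Let $Z_0$ consist of the terms with $\sum T_a\le N^{1.1}$. The norm bound in Lemma 12 and the inequality $1-|v_l|\ge1-|z_l|$ give
$$|Z_0|\le2NC^{k+1},\qquad|Z-Z_0|\le2NC^{k+1}e^{-cN^{0.1}}.\tag{11}$$

For $t\le0$ we have $f^{x,S}_W(t)=f^{y,S}_W(t)$. For $t\ge1$, every term of (1) with $t_1<S$ has a gap exceeding $N/(2k)$. Since $1-|z_l|\ge N^{-0.96}$, these terms have total weight at most $e^{-N^{0.03}}$. Thus
$$\mathbb E_xZ_0-\mathbb E_yZ_0=u^{1-S}H_W(s)+O(e^{-N^{0.02}}).$$

Now average over $S$. Since $|s(S+N)|=O(N^{-0.04})$, we have $u^{1-S}=u^{N+1}(1+o(1))$ uniformly. Also $|u^{N+1}|\to1/e$. So the averaged difference has modulus at least $|H_W(s)|/4$.

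By (11), the total variation distance is at least
$$\frac{|H_W(s)|}{16NC^{k+1}}\ge\exp(-C'(\log N)^{2+\varepsilon}).$$
Since $\varepsilon$ was arbitrary, the theorem follows. ∎

### Proof of Theorem 2

Let two distinct $n$-bit strings first differ at position $d$. Extend both by $1$'s in both directions. A trace of the extension started at $d-n$ can be generated from a trace of the original string, by attaching independent traces of the padding. By Theorem 3 with $N=n$, the original trace laws are at distance at least $\tau=\exp(-(\log n)^{2+\varepsilon/2})$.

For each pair of strings, fix an event whose two probabilities differ by at least $\tau$. By Hoeffding's inequality, $O(n/\tau^2)$ traces estimate the probabilities of all these events within $\tau/3$, except with probability $2^{-n}$. Only the true string is consistent with all the estimates. ∎

## 6. Random strings

The *source* of an output bit is the value of the pointer when that bit is emitted. The numbers of outputs with each source are i.i.d., with exponential tails and mean $\mu=(\iota+\kappa)/(1-\iota)$. By Bernstein's inequality, the number $Q_m$ of outputs from $m$ consecutive inputs satisfies
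$$\Pr[|Q_m-\mu m|\ge t]\le2\exp(-c\min\{t^2/m,\,t\}).\tag{12}$$

### 6.1 Matching and searching

**Lemma 13.** Let $\ell$ be large and odd, $m=\ell^5$, and $m'=\lfloor\mu(m-\ell^3/4)\rfloor$. There is a relation "$v$ matches $a$" between $v\in\{\pm1\}^{m'}$ and $a\in\{\pm1\}^m$, decidable in time $O(m)$, such that for uniform $a$:

(i) each fixed $v$ matches $a$ with probability at most $e^{-c\ell}$;

(ii) with probability at least $1-e^{-c\ell}$, a trace of $a$ has at least $m'$ bits and its first $m'$ bits match $a$.

*Proof.* Split $a$ into $\ell^2$ consecutive blocks $I_j$ of length $\lambda=\ell^3$. Let $O_j$ be a longest integer interval of odd size in $[\mu\lambda(j-\frac34),\mu\lambda(j-\frac14)]$. Declare a match if the majority of $a$ on $I_j$ equals the majority of $v$ on $O_j$ for at least $(\frac12+c_2)\ell^2$ values of $j$. Here $c_2>0$ is a small constant. Part (i) follows from Hoeffding's inequality.

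For (ii), by (12) and a Chernoff bound, the channel operations have the following properties except with probability $e^{-c\ell}$:

- for every $j$, the first $j\lambda$ inputs produce a number of outputs within $\mu\lambda/8$ of $\mu j\lambda$;
- every $O_j$ contains at least $c\lambda$ copied bits.

Condition on such a sequence of operation types. The bits in $O_j$ then have sources in $I_j$, so the $\ell^2$ pairs of majorities are independent. Each pair consists of two majorities of $O(\lambda)$ independent uniform bits, of which at least $c\lambda$ are shared.

Given the sum $\Sigma$ of the shared bits, the two majorities are independent. Their conditional means are odd nondecreasing functions of $\Sigma$, so the product of these means is nonnegative. By the central limit theorem, $|\Sigma|\ge\sqrt\lambda$ with probability bounded below, and in that case both means are bounded away from zero.

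So each pair agrees with probability at least $\frac12+2c_2$, if $c_2$ is small enough. Hoeffding's inequality proves (ii). ∎

For $j_0\le j$, an *$\ell$-search for $j$ from $j_0$* reads a trace of $x$ started at $j_0$. It stops the first time the last $m'$ bits match $x_j\cdots x_{j+m-1}$. It *succeeds* if it stops at a bit with source in $[j,j+m)$.

Let $\operatorname{fail}_\ell(j_0,j)$ be its failure probability given $x$. This depends only on $x_{j_0},\dots,x_{j+m-1}$. For uniform $x$,
$$\mathbb E\big[\operatorname{fail}_\ell(j_0,j)\mid x_{<j}\big]\le(1+\mu(j-j_0))e^{-c\ell}.\tag{13}$$
Indeed, the outputs with source below $j$ are independent of $x_j\cdots x_{j+m-1}$, and their expected number is $\mu(j-j_0)$. So (i) bounds the chance of stopping too early. Part (ii) bounds the chance of stopping too late or never.

### 6.2 Proof of Theorem 1

Set
$$N=\lceil(\log n)^{0.85}\rceil,\quad N_1=\lceil N^{1.1}\rceil,\quad N_2=\lceil2N_1/\mu\rceil,\quad\tau=\exp(-(\log N)^{2+\varepsilon/2}).$$
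We use $\lceil\tau^{-5}\rceil$ traces, which is at most $\exp((\log\log n)^{2+\varepsilon})$ for large $n$. The quantity $1/\tau$ exceeds every fixed power of $\log n$, and is smaller than $\exp((\log n)^c)$ for every fixed $c>0$.

Choose odd integers $\ell_1\sim(\log n)^2$ and $\ell_2\sim(\log n)^{0.04}$. Put $m_1=\ell_1^5$ and $m_2=\ell_2^5$.

The algorithm extends $x_1\cdots x_n$ on both sides by uniform bits of its own, generated as needed. It attaches independent traces of this padding, so that each trace becomes a trace started at $-4m_1$.

It then recovers $x_d$ for $d=1,\dots,n$ in order. We define all error events using the true prefix $x_{<d}$ and take a union bound over $d$. The same traces can therefore be used at every step.

**Coarse alignment.** By (12), (13) and a union bound, the following hold in every trace, except with total probability $n^{-\omega(1)}$:

- for every multiple $j$ of $m_1$ in $[-4m_1,n]$, the $\ell_1$-search for $j$ from $-4m_1$ succeeds;
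- any $m_1$ consecutive inputs in $[-4m_1,n]$ produce between $\mu m_1/2$ and $2\mu m_1$ outputs.

Call this event $\mathcal G$. On $\mathcal G$ the stopping times increase with $j$. So one left-to-right scan of each trace finds them all, as the required bits of $x$ become known.

At step $d$ we use the multiple of $m_1$ in $(d-4m_1,d-3m_1]$. Its search marks in each trace a bit with source in $(d-4m_1,d-2m_1)$.

**Choosing a fine anchor.** Consider the positions $j=d-2N-rm_2$ for $1\le r\le\lceil\log n\rceil$. Call $j$ *good* if $\operatorname{fail}_{\ell_2}(d-4m_1,j)\le\tau^2$.

By (13) and Markov's inequality, conditionally on $x_{<j}$, the position $j$ is good with probability at least $1-e^{-3}$. Whether the candidates to its left are good is determined by $x_{<j}$. So a good position exists except with probability $n^{-3}$.

These failure probabilities depend only on the known prefix. The algorithm estimates each within $\tau^2$ using $\lceil\tau^{-5}\rceil$ simulations, and selects the position $j$ with the smallest estimate. The failure probability of this $j$ is at most $3\tau^2$.

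**Ideal excerpts.** For any $y$ with $y_{<d}=x_{<d}$, consider the following experiment. Perform the $\ell_2$-search for $j$ from $d-4m_1$ on a trace of $y$. If it fails, return $\bot$. Otherwise skip $\lfloor\mu(d-N-j)\rfloor$ outputs and return the next $N_1$ bits. Call the result the *ideal excerpt*, and let $\pi_y$ be its law.

Let $E$ be the event that the search succeeds and that the pointer after the skip is within $N^{0.9}$ of $d-N$. We have $d-N-j=O((\log n)^{1.2})$, $m_2=o(N^{0.9})$ and $N^{1.8}\ge(\log n)^{1.53}$. So (12) gives $\Pr[E]\ge1-4\tau^2$.

The event $E$, and the value of the pointer on $E$, depend only on $x_{<d}$ and on the channel randomness up to the end of the skip. Later operations are independent of these. So, conditionally on $E$, the excerpt is the beginning of a fresh trace, whose starting point has the same law for every $y$. Theorem 3 gives
$$d_{\rm TV}(\pi_y,\pi_{y'})\ge\tau-8\tau^2\qquad\text{whenever }y_d\ne y'_d.\tag{14}$$
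By (12) again, changing $y$ at positions $\ge d+N_2$ changes $\pi_y$ by at most $5\tau^2$ in total variation.

**Observed excerpts.** In each actual trace, the algorithm examines the first $\lceil8\mu m_1\rceil$ windows that begin after the coarse mark. At the first window that matches $x_j\cdots x_{j+m_2-1}$, it skips and reads as above. If there is no match, it returns $\bot$.

Compare this with the ideal experiment run on the part of the same trace with sources $\ge d-4m_1$. Suppose that $\mathcal G$ holds and the ideal search succeeds. All the examined windows lie in this part of the trace. They include the window at which the ideal search stops, for two reasons:

- the inputs in $[d-2m_1,d-m_1)$ lie between the mark and $j$, and produce more outputs than the length of a window;
- the inputs in $[d-4m_1,d)$ produce at most $8\mu m_1$ outputs.

So on $\mathcal G$, the observed and ideal excerpts coincide whenever the ideal excerpt is not $\bot$.

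**Deciding the bit.** The *candidates* are the $2^{N_2}$ strings $y$ that agree with $x$ before $d$ and equal $1$ from $d+N_2$ on. For each candidate, the algorithm simulates $\lceil4^{N_1+1}\tau^{-5}\rceil$ ideal excerpts. By Hoeffding's inequality applied to each possible value, the empirical law $\hat\pi_y$ is within $\tau^2$ of $\pi_y$.

For each pair of candidates, form the set $\{v:\hat\pi_y(v)>\hat\pi_{y'}(v)\}$. The *score* of a candidate $y$ is the largest absolute difference, over all these sets, between the $\hat\pi_y$-probability of the set and its frequency among the observed excerpts. The algorithm outputs the bit $y_d$ of a candidate with least score.

Given $x$ and the simulations, the ideal excerpts of the actual traces are i.i.d. with law $\pi_x$. By Hoeffding's inequality, their frequencies on all these sets and on $\{\bot\}$ are within $\tau^2$ of the true probabilities. On $\mathcal G$, the observed excerpts then differ from the ideal ones in at most a $4\tau^2$ fraction of the traces.

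Hence the candidate that agrees with $x$ before $d+N_2$ has score at most $11\tau^2$. By (14), any candidate with the wrong bit at $d$ has score at least $\tau-21\tau^2>11\tau^2$. So the algorithm outputs $x_d$.

**Error probability and time.** At each step, the Hoeffding estimates fail with total probability at most $2^{O(N_1)}e^{-2/\tau}=n^{-\omega(1)}$. The overall error probability is therefore at most $n\cdot n^{-3}+n^{-\omega(1)}\le1/n$.

The coarse scans take time $n^{1+o(1)}$ in total. Since $N_1,N_2=O((\log n)^{0.935})$, the rest of each step takes time $2^{O(N_1)}\tau^{-O(1)}=n^{o(1)}$. These time bounds hold except with probability $n^{-\omega(1)}$, and the algorithm halts if they are exceeded. ∎

## References

[BVW] A. Burudgunte, P. Valiant, H. Wang. *Quasipolynomial trace reconstruction.* arXiv:2607.04073, 2026.

[C1] Z. Chase. *New lower bounds for trace reconstruction.* Ann. Inst. H. Poincaré Probab. Statist., 2021.

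[C2] Z. Chase. *Separating words and trace reconstruction.* STOC 2021.

[DOS] A. De, R. O'Donnell, R. Servedio. *Optimal mean-based algorithms for trace reconstruction.* STOC 2017.

[HPPZ] N. Holden, R. Pemantle, Y. Peres, A. Zhai. *Subpolynomial trace reconstruction for random strings and arbitrary deletion probability.* Math. Stat. Learn. 2; arXiv:1801.04783.

[NP] F. Nazarov, Y. Peres. *Trace reconstruction with $\exp(O(n^{1/3}))$ samples.* STOC 2017.

[PZ] Y. Peres, A. Zhai. *Average-case reconstruction for the deletion channel: subpolynomially many traces suffice.* FOCS 2017.

[R] I. Rubinstein. *Average-case to (shifted) worst-case reduction for the trace reconstruction problem.* ICALP 2023; arXiv:2207.11489.
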